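\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ov}{{\bigcirc}}
\newcommand{\kar}{{\square}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A sharp non-topological restriction on real elliptic surfaces via necklace diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp inequality for the real part of a real elliptic surface $E(n)$, $n\ge3$, which need not have a section. The inequality depends on the parities of the genera of the components. It is not of topological origin: for every $n\ge3$ we construct a totally real elliptic Lefschetz fibration that violates it by $\lfloor 2(n-1)/3\rfloor$. Hence $E(n)$ carries an anti-symplectic involution whose fixed surface is not homeomorphic to the real part of any real algebraic surface diffeomorphic to $E(n)$. The same necklace diagrams give smooth real pseudoholomorphic curves of bidegree $(2n,4)$ on the hyperboloid whose real schemes are algebraically unrealizable.
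\end{abstract}

\maketitle

\section{Introduction}

An \emph{elliptic Lefschetz fibration} is a map from a closed oriented 4-manifold to $S^2=\CP^1$ whose regular fibers are tori and whose singular fibers are irreducible, with one node given by the complex model $z_1^2+z_2^2$. By the theorem of Moishezon and Livn\'e \cite{Mo}, it has $12n$ singular fibers and, for $n\ge1$, is isomorphic to a holomorphic fibration $E(n)$. The fibration is \emph{real} if it is equipped with an orientation preserving involution covering the complex conjugation of the base. It is \emph{totally real} if, in addition, all critical values are real. By a \emph{real elliptic surface} $E(n)$ we mean a compact complex surface diffeomorphic to $E(n)$, together with an anti-holomorphic involution. In both cases the fixed point set is called the \emph{real part}.

A basic question is how much of the Moishezon--Livn\'e theorem survives over the reals. Salepci \cite{Sa} classified totally real fibrations by necklace diagrams and found non-algebraic ones, already for $n=1$. That obstruction concerns the projection, and it does not prevent the underlying involution from being diffeomorphic to an algebraic one. Degtyarev and Salepci \cite{DS} proved that all maximal fibrations with a real section are algebraic. Bihan and Mangolte \cite{BM} determined the real parts of real elliptic surfaces with a real section; these have at most one component other than a sphere, unless they consist of two tori or two Klein bottles. Without a real section there can be many such components. Degtyarev, Itenberg and Kharlamov \cite{DIK} described how these surfaces arise from their Jacobians.

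In this note we show that the algebraic and the topological theories differ already in the homeomorphism type of the real part. Let a closed surface $\Sigma$ consist of $p$ spheres and $s$ other components, of Euler characteristics $2-2g_1,\dots,2-2g_s$, and put
\[
\nu(\Sigma)=p+\sum_{i=1}^s\Bigl(2\Bigl\lfloor\frac{g_i}2\Bigr\rfloor+4\Bigr).
\]
Let $n\ge3$. Our main results are Theorems~\ref{bound}, \ref{sharp} and~\ref{violate}. The first two say that the real part of every real elliptic surface $E(n)$ with $s\ge2$ satisfies
\[
\nu(X_\R)\le 8n-4,
\]
and that equality occurs for each $n$. The third provides, for each $n$, a totally real Lefschetz fibration $E(n)$ with $s=n-1$ and
\[
\nu(X_\R)=8n-4+\Bigl\lfloor\frac{2(n-1)}3\Bigr\rfloor .
\]
Its real structure is anti-symplectic for a form deformation equivalent to a K\"ahler one. The smallest example is a real $E(3)$ whose real part consists of seven spheres, a surface of genus 2 and a surface of genus 4. The parity restrictions of Fiedler and Viro for plane curves of degree 8 (see \cite{Vi}) have a similar appearance, but they are topological, whereas ours cannot be.

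The examples also bear on the real symplectic isotopy problem. It asks whether the real part of a smooth real pseudoholomorphic curve in $\CP^2$ or in a Hirzebruch surface is isotopic to that of a homologous real algebraic curve; see \cite{BB,O2}. Algebraic unrealizability is known for arrangements with respect to a line or a pencil \cite{OS,BB} and for complex orientations \cite{O2}. Welschinger \cite{We} found unrealizable real schemes on Hirzebruch surfaces of degree at least 2, using the exceptional section, which need not be pseudoholomorphic for his curves. Corollary~\ref{quadric} answers the question negatively for $\CP^1\times\CP^1$, where no such section is present.

The graphs we use are a part of Orevkov's real dessins d'enfants \cite{O1,DIK}, and we count singular fibers in their regions as in Degtyarev's work on skeletons \cite{De}. The passage from tetragonal to trigonal curves is the cubic resolvent method, cf.\ \cite{OS}. The new ingredients are a discharging argument on these graphs and the necklace diagrams that escape it. The only algebraic input to the inequality is that the Weierstrass coefficient $g_2$ has positive zeros.

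\section{Real loci of real elliptic surfaces and necklace diagrams}

Throughout, $n\ge3$. A complex surface diffeomorphic to $E(n)$ is a relatively minimal elliptic surface over $\CP^1$, without multiple fibers and with $\chi(\mathcal O)=n$; see \cite{FM}. Its canonical class is $n-2$ times the fiber, so every real structure preserves the fibration. If the real part is non-empty, the real structure of the base is the standard one.

Let $L=\mathcal O_{\CP^1}(n)$. For smooth real sections $u$ of $L^4$ and $v$ of $L^6$, put $\Delta=4u^3+27v^2$. We call the pair $(u,v)$ \emph{positive} if $u$ and $v$ are holomorphic near every zero of $u\Delta$ and all these zeros are simple. Along $\RP^1$ we trivialize $L^2$ by a real section which is locally a square of a real section of $L$. Then $u,v,\Delta$ become real functions.

At a real zero of $\Delta$ we have $u<0$ and $v\ne0$. We label the zero by $\times$ if $v>0$ and by $\circ$ if $v<0$. Accordingly, the node of $y^2=x^3+ux+v$ has real branches or is solitary. The zeros divide $\RP^1$ into \emph{stones}, where $\Delta<0$, and \emph{gaps}, where $\Delta>0$. Following \cite{Sa}, a stone with ends $\circ\circ$, $\times\times$, $\circ\times$, $\times\circ$ is denoted by $\ov$, $\kar$, $<$, $>$, respectively. The cyclic sequence of stones is the \emph{necklace diagram}.

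We call $\ov$ and $\kar$ \emph{beads}, and $<$ and $>$ \emph{arrows}. A \emph{run} is a maximal sequence of consecutive beads of the same type, arrows being ignored. Its \emph{length} is the number of its beads.

We say that a Morse function $\Sigma\to\RP^1$ \emph{follows} a necklace diagram if its critical points are one saddle over each $\times$ and one extremum over each $\circ$, and its regular fibers consist of one circle over the gaps and of zero or two circles over the stones. If the diagram is empty, we only require that there be no critical points and at most two circles in a fiber.

\begin{lemma}\label{generic}
Let $X$ be a real elliptic surface $E(n)$ with disconnected real part. Then $X_\R$ carries a function that follows the necklace diagram of some positive pair.
\end{lemma}

\begin{proof}
Let $u,v$ be the Weierstrass coefficients of the Jacobian of $X$. They are real holomorphic sections of $L^4$ and $L^6$. The real part of a smooth real fiber of $X$ is one circle if $\Delta>0$, and zero or two circles if $\Delta<0$.

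Suppose first that $u\equiv0$. Then every smooth real fiber has exactly one real circle, and the singular fibers are of types $\mathrm{II},\mathrm{IV},\mathrm I_0^*,\mathrm{IV}^*,\mathrm{II}^*$. We claim that a real singular fiber has an invariant component of multiplicity one. Except for $\mathrm I_0^*$, the number of components of multiplicity one is odd, and the claim is clear. For $\mathrm I_0^*$, the four such components meet the central one in an equianharmonic quadruple. The real structure fixes one of these points, since two conjugate pairs would have a real cross-ratio.

The smooth points of the fiber on an invariant component form an affine line, which has a real point. Thus there is a local real section through every real fiber. The circles over the regular values are dense in $X_\R$, so $X_\R$ is connected, a contradiction.

Hence $u\Delta\not\equiv0$. Choose a conjugation invariant collection of small disjoint discs around its zeros. In each disc we perturb $(u,v)$ holomorphically and equivariantly so that the zeros of $u\Delta$ become simple, and we cut the perturbation off near the boundary, where $u\Delta\ne0$. The result is a positive pair. It remains to choose the perturbation in a disc $U$ around a real singular fiber so as to preserve the real part.

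Take a holomorphic section of $X$ over $U$ and add its conjugate. This gives a real divisor of fiber degree 2. Contract the fiber components that it misses. The resulting surface $Y$ has only rational double points, and its central fiber is reduced. The divisor presents $Y$ as $w^2=f_x(y_0,y_1)$, where $f_x$ is a real holomorphic family of non-zero binary quartics. Suitably normalized, the two classical invariants of $f_x$ are $u$ and $v$.

Perturbations of the coefficients of $f_x$ by polynomials in $x$ are versal for the singular points of $Y$. Indeed, at a root $y_*$ of multiplicity $m$, the Tjurina algebra is generated over $\C\{x\}$ by the powers $(y-y_*)^i$ with $i\le m-2$, and quartics realize these jets independently at all the multiple roots. By the Brieskorn--Artin theorem \cite{Ar}, the family admits a simultaneous resolution with central member $X|_U$ after a finite base change with smooth source. The construction is canonical, hence defined over $\R$.

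Real points of the new base are Zariski dense. So we obtain an arbitrarily small real perturbation $\tilde f$ for which $u\Delta$ has simple zeros and the surface $w^2=\tilde f$ is equivariantly diffeomorphic to $X|_U$, fiberwise near the boundary. Over $U$ we use the projection of this surface as our function. Its nodes have the same real type as those of its Jacobian, so the function follows the necklace diagram.
\end{proof}

\begin{lemma}\label{locus}
Let a closed surface $\Sigma$ carry a function following a non-empty necklace diagram. Suppose that $\Sigma$ consists of $p$ spheres and $s\ge2$ other components. Then the diagram has $p+s$ stones $\ov$, forming at least $s$ runs. The $\kar$-runs fall into $s$ non-empty groups, of total lengths $g_1,\dots,g_s$, such that the non-spherical components have Euler characteristics $2-2g_i$.
\end{lemma}

\begin{proof}
Cut $\Sigma$ along one fiber in each gap. The piece over an arrow is an annulus. The piece over $\kar$ is connected, of Euler characteristic $-2$. The piece over $\ov$ is either the disjoint union of an annulus and a sphere, or a pair of discs; in the second case we call the stone a \emph{cut}.

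Without cuts we would have $s\le1$. So the components of $\Sigma$ are one sphere for each $\ov$ that is not a cut, and one surface for each interval between consecutive cuts. The latter has Euler characteristic $2-2g$, where $g$ is the number of stones $\kar$ in the interval. This gives $p+s$ stones $\ov$ and the required groups. There are at least $s$ runs of type $\kar$, and equally many of type $\ov$.
\end{proof}

\section{Monodromy of stones and fillings}

A gap is \emph{essential} if its ends have different labels. We encode a necklace diagram by a cyclic word, writing $o$ for a bead, $Z$ for an arrow and $T$ for an essential gap. Two consecutive beads have the same type exactly when an even number of letters $T,Z$ separates them. We denote the numbers of these letters by $|T|$ and $|Z|$, and assume from now on that $|T|+|Z|>0$.

On the circle we mark one point for each $Z$, called an \emph{arrow point}, and two points for each $T$. The two points of a $T$ bound a \emph{short arc}. All other arcs between consecutive marked points are \emph{long}. For a long arc, let $a\ge0$ be the number of its beads and $z\in\{0,1,2\}$ the number of its ends that are arrow points. The \emph{weight} of an arc is
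\[
2\quad\text{if it is short},\qquad 1-z-a\quad\text{if it is long}.
\]

The weights are winding numbers of the following function. Put
\[
\lambda=-\frac{4u^3}{27v^2},\qquad q=\frac{1-\sqrt\lambda}{1+\sqrt\lambda},\qquad \operatorname{Re}\sqrt\lambda\ge0 .
\]
The \emph{wall} is the set where $\lambda\in[-\infty,0]$, that is, where $j=4u^3/\Delta$ lies in $[0,1]$. Off the wall, $q$ takes values in the open unit disc, and its zeros are those of $\Delta$. On the two sides of the wall, $q$ has conjugate values on the unit circle. There $q=1$ exactly when $u=0$, and $q=-1$ exactly when $v=0$.

Let $\gamma$ be a circle in the upper hemisphere, parallel and close to $\RP^1$. It bounds a disc in this hemisphere and is oriented accordingly.

\begin{lemma}\label{collar}
Let $(u,v)$ be a positive pair given near $\RP^1$, and let $u$ have $b$ real zeros. The restriction of the pair to $\gamma$ extends over an outer collar in which $\Delta$ has no zeros and $u$ has exactly $b/2-|T|$ zeros, all simple and positive, with the following property. The outer circle meets the wall transversally, exactly at the marked points. At these points $v=0$, and the winding number of $q$ along each arc equals its weight.
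\end{lemma}

\begin{proof}
We may replace $\gamma$ by $\RP^1$ with small detours over the real zeros of $u\Delta$. Along a detour, the vanishing function makes a clockwise half-turn.

The two rays $u=0$ divide the region $\{\Delta>0\}\subset\R^2$ into three contractible parts, with $\{u>0\}$ in the middle. Suppose that in some gap the path crosses the same ray twice in succession. The two detours together amount to a clockwise loop around $u=0$. We remove both crossings by a collar containing one positive zero of $u$. After $b/2-|T|$ such steps, an essential gap crosses each ray once and the other gaps cross neither. All further homotopies avoid $u\Delta=0$.

In an inessential gap, and near the ends of an essential one, $q$ lies in $(0,1)$. The region $\{\Delta<0\}\subset\R^2$ is contractible. So we may assume that $v$ has no zero on a bead and one simple zero on an arrow. Each of the two detours of a stone contributes $-\frac12$ to the winding of $q$. Hence a bead contributes $-1$, while an arrow contributes $-\frac12$ before and $-\frac12$ after a crossing of the wall at $v=0$.

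For an essential gap we may use the model $u=1-x^2$, $v=\pm10x$, with $x$ running slightly above a neighborhood of $[-1,1]$. Near each of the points $x=\mp1$, the argument of $\lambda$ decreases by $3\pi$ and the path crosses the wall once. There are no other crossings.

Before the first crossing, $q$ moves from $(0,1)$ to $e^{i\varepsilon}$, for some small $\varepsilon>0$. Between the crossings it starts at $e^{-i\varepsilon}$ and passes by 1. It then goes once counterclockwise along the unit circle and passes by 1 again, ending at $e^{i\varepsilon}$. After the second crossing it returns from $e^{-i\varepsilon}$ to $(0,1)$. Sliding both crossings along the wall to $q=-1$ turns these three contributions into $\frac12$, $2$ and $\frac12$.

Thus a short arc has winding number 2, and a long arc has winding number $-a+\frac{2-z}2-\frac z2=1-z-a$.
\end{proof}

The \emph{monodromy} of a necklace diagram is the monodromy along $\gamma$, with values in $PSL(2,\Z)$; cf.\ \cite{Sa}. In the upper half-plane, the wall lifts to the trivalent tree dual to the Farey tessellation. An arc of weight $w$ lifts to a path in a complementary region, joining the midpoints of two edges that are $w$ steps apart. So we obtain the following.

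\begin{corollary}\label{monodromy}
If $w_1,\dots,w_\ell$ are the weights of the arcs in cyclic order, the monodromy is conjugate to $M(w_1)\cdots M(w_\ell)$, where $M(w)=\left(\begin{smallmatrix}w&-1\\1&0\end{smallmatrix}\right)$. \qed
\end{corollary}

Regard the marked circle as the boundary of a disc. Let $\Gamma$ be a graph in this disc whose inner vertices are trivalent and which meets the boundary in univalent vertices, exactly at the marked points. Loops and closed components are allowed, but circles without vertices are not. The \emph{regions} are the compact surfaces obtained by cutting the disc along $\Gamma$. Let $c(R)$ be the number of corners of a region $R$ at inner vertices, and put
\[
k(R)=c(R)+(\text{sum of the weights of the arcs of }R).
\]

\begin{definition}
The graph $\Gamma$ is a \emph{filling} of the necklace diagram if $k(R)\ge0$ for every region $R$. We denote the number of its inner vertices by $V$.
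\end{definition}

\begin{proposition}\label{filling}
The necklace diagram of a positive pair has a filling with $V+|T|=2n$.
\end{proposition}

\begin{proof}
Attach the collar of Lemma~\ref{collar} to the disc bounded by $\gamma$. We may take the pair to be holomorphic near the new zeros of $u$. After a small perturbation away from the boundary and from the zeros of $u\Delta$, the pair is transversal to the wall. Let $\Gamma$ be the preimage of the wall.

Near a zero of $u$ we have $\lambda=t^3$ in an orientation preserving local coordinate $t$. So these zeros are the inner vertices of $\Gamma$, and they are trivalent. Since $u$ has $4n$ zeros on the sphere,
\[
V=\frac{4n-b}2+\frac b2-|T|=2n-|T|.
\]

Consider a part of the boundary of a region $R$ that runs along $\Gamma$. It is either closed, or starts and ends at $q=-1$. On it, $q$ stays on the unit circle and equals 1 only at the corners. At each corner, $q$ passes through 1 counterclockwise, because the zero of $u$ is positive. Hence the total winding number of $q$ along $\partial R$ is $k(R)$. It also equals the number of zeros of $\Delta$ in $R$, all of which are positive. Thus $k(R)\ge0$.

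Finally, delete the circles without vertices. This merges regions and adds their numbers $k$.
\end{proof}

\section{The inequality and its consequences}

Put $\psi(0)=0$, $\psi(a)=1$ for odd $a$, and $\psi(a)=2$ for even $a>0$. Let $H(a)=a+\psi(a)$, so that $H(a)=2\lfloor a/2\rfloor+2$ for $a>0$. Note that $H(a+a')\le H(a)+H(a')$.

\begin{proposition}\label{discharge}
If a necklace diagram with at least two runs has a filling, then
\[
\sum_{\text{runs}}H(\text{length})\le4(V+|T|)-4 .
\]
\end{proposition}

\begin{proof}
The hypothesis implies $|T|+|Z|\ge2$. A \emph{chord} is an edge joining two marked points. A \emph{monogon} is a disc region bounded by a loop of $\Gamma$ and having one corner. The other edge at the vertex of this loop is its \emph{stem}.

\smallskip\noindent\emph{Reduction.}
Suppose that some disc region is bounded by a chord and by a long arc with $a=0$, $z=1$. This arc lies between adjacent letters $Z$ and $T$. Delete the two letters and the chord. The edge that ended at the far end of the short arc becomes the stem of a new monogon, for which $k=1$.

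The deleted short arc and the two neighboring long arcs are replaced by one long arc. Its weight is smaller than their total weight by 2, and the two outer corners of the new vertex make up for this. So we again have a filling, with the same runs and the same $V+|T|$. We may therefore assume that no such region exists.

\smallskip\noindent\emph{Charges.}
Give each region the charge
\[
\mu(R)=k(R)+c(R)+\sum_{\text{long arcs of }R}\bigl(5-z-\psi(a)\bigr).
\]
It is even, since $\psi(a)\equiv a\bmod2$. There are $|T|+|Z|$ long arcs, and the sum of their numbers $z$ is $2|Z|$. Hence
\[
\sum_R\mu(R)=6V+8|T|+2|Z|-\sum_{\text{long arcs}}H(a).
\]
There are $2|T|+|Z|$ marked points, so Euler's formula gives $\sum_R\chi(R)=1+\frac12(V+2|T|+|Z|)$. Therefore
\[
\sum_R\bigl(\mu(R)-4\chi(R)\bigr)=4(V+|T|)-4-\sum_{\text{long arcs}}H(a).
\]
The beads of a run are those of one or several long arcs, and $H$ is subadditive. It thus suffices to redistribute the charges so that every region has at least $4\chi(R)$. We make the following payments, each of amount 2.
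\begin{enumerate}
\item Each monogon is paid by the region on the other side of its loop.
\item Consider a chord that joins an arrow point to an end of a short arc, or joins the two ends of one short arc. The side adjacent to the short arc is paid by the other side.
\end{enumerate}
The charges remain even.

The boundary of a region consists of arcs and of \emph{paths} along $\Gamma$, which may be closed. Define the \emph{value} of a path as the sum of
\begin{itemize}
\item the number of its corners;
\item $\frac12$ for each end at an arrow point, and $\frac32$ for each other end that adjoins a long arc of the region;
\item the payments received along the path, minus those made.
\end{itemize}
The final charge of $R$ is then
\begin{equation}\label{final}
k(R)+\sum_{\text{long arcs of }R}\bigl(2-\psi(a)\bigr)+\sum_{\text{paths of }R}\text{value}.
\end{equation}

All terms here are non-negative. Indeed, a payment (1) is covered by the two outer corners at the vertex of the loop. A payment (2) is made by a side whose ends are worth 2 or 3. We call a corner \emph{spare} if it is not used to cover a payment (1). If a non-closed path makes a payment (1), there are two possibilities:
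\begin{itemize}
\item the stem ends at an inner vertex, where the path has two spare corners; or
\item the stem ends at a marked point, and the whole path consists of the stem, the loop and the stem again.
\end{itemize}

Regions with $\chi\le0$ are now settled. For a disc region it is enough, by parity, to show that the final charge exceeds 2. There are four cases.

\smallskip\noindent\emph{No arcs.}
Here $k=c\ge1$. A monogon has final charge 4. If $c\ge2$ and the region makes no payment, its charge is $2c\ge4$. If it makes a payment, then $k=c\ge4$.

\smallskip\noindent\emph{Only short arcs.}
Here $k\ge3$, unless the region is bounded by one short arc and a chord. In that case $k=2$ and the region receives 2.

\smallskip\noindent\emph{Both short and long arcs.}
At least two paths join a long arc to a short one, and we claim that each has value at least $\frac32$. This is clear unless the end adjoining the long arc is an arrow point. In that case the path is either a chord, which receives 2, or has a spare corner.

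\smallskip\noindent\emph{Only long arcs.}
Suppose that there are $r$ arcs and $r$ paths. Let the $i$-th path have $c_i$ corners and $z_i$ ends at arrow points, and let it make $p_i$ payments. Its value is $c_i+3-z_i-2p_i$. A path with two spare corners has value at least 3, so we may assume that there is none. Then $p_i\le1$ for all $i$. Since $k=\sum_i(c_i+1-z_i)-\sum a$, the expression \eqref{final} equals
\[
2k+\sum\bigl(a-\psi(a)\bigr)+\sum_{i=1}^r(4-2p_i).
\]
As $a\ge\psi(a)$, this exceeds 2 unless $r=1$, $p_1=1$ and $k=0$.

In this remaining situation, the path is one of three things: a stem with a loop at an arrow point, a chord joining the ends of a short arc, or a chord joining an arrow point to an end of a short arc. The first two force $|T|+|Z|=1$. In the third, $k=-a$, so $a=0$, and such regions were removed by the reduction.
\end{proof}

\begin{theorem}\label{bound}
Let $X$ be a real elliptic surface $E(n)$, $n\ge3$, whose real part consists of $p$ spheres and $s\ge2$ other components. Then these components have Euler characteristics $2-2g_i$ with integers $g_i\ge1$, and
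\[
\nu(X_\R)=p+\sum_{i=1}^s\Bigl(2\Bigl\lfloor\frac{g_i}2\Bigr\rfloor+4\Bigr)\le8n-4 .
\]
\end{theorem}

\begin{proof}
Take a positive pair given by Lemma~\ref{generic}. If its necklace diagram is empty, $X_\R$ consists of two surfaces of Euler characteristic zero, and $\nu=8$.

Otherwise apply Lemma~\ref{locus}. Since $H(a)\ge a+1$ for $a>0$, the sum of $H$ over the $\ov$-runs is at least $(p+s)+s$. By subadditivity, the sum over the $\kar$-runs is at least $\sum H(g_i)$. Propositions~\ref{filling} and~\ref{discharge} now give
\[
\nu(X_\R)=p+2s+\sum H(g_i)\le8n-4.\qedhere
\]
\end{proof}

On the hyperboloid $\RP^1\times\RP^1$, let $\langle p\sqcup1\langle g_1\rangle\sqcup\dots\sqcup1\langle g_s\rangle\rangle$ denote the real scheme with $p+s$ contractible ovals lying outside each other, of which $p$ are empty and the others contain $g_1,\dots,g_s\ge1$ empty ovals.

\begin{corollary}\label{curves}
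If a smooth real algebraic curve of bidegree $(2n,4)$, $n\ge3$, in $\CP^1\times\CP^1$ has this real scheme with $s\ge2$, then $p+\sum(2\lfloor g_i/2\rfloor+4)\le8n-4$.
\end{corollary}

\begin{proof}
The double cover branched along the curve is an elliptic surface $E(n)$. For one of the two lifts of the conjugation, its real part is the double of the union of $p$ discs and of $s$ discs with $g_1,\dots,g_s$ holes.
\end{proof}

\section{Necklace diagrams and curves on the hyperboloid}

A smooth conjugation invariant surface in $\CP^1\times\CP^1$ which is symplectic for a standard product form is holomorphic for some tame real almost complex structure; see \cite[\S1]{O2}. We call it a \emph{real pseudoholomorphic curve}. We write $S_g$ for the closed orientable surface of genus $g$.

\begin{proposition}\label{realize}
Consider a necklace diagram with $6n$ stones and trivial monodromy which contains an arrow and two adjacent stones $\ov$. Let $g_1,\dots,g_s$ be the lengths of its $\kar$-runs, and let $p+s$ be the number of stones $\ov$.
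\begin{enumerate}
\item There is a real pseudoholomorphic curve $C$ of bidegree $(2n,4)$ with real scheme $\langle p\sqcup1\langle g_1\rangle\sqcup\dots\sqcup1\langle g_s\rangle\rangle$.
\item The double cover branched along $C$ is a totally real Lefschetz fibration $E(n)$ with real part $pS^2\sqcup S_{g_1}\sqcup\dots\sqcup S_{g_s}$. Its real structure is anti-symplectic for a symplectic form deformation equivalent to a K\"ahler form.
\end{enumerate}
\end{proposition}

\begin{proof}
For a binary quartic $f$, let $u(f),v(f)$ be its invariants of degrees 2 and 3, normalized so that $y^2=x^3+ux+v$ is the Jacobian of $w^2=f$. Real quartics with $\Delta>0$ are those with four distinct roots, exactly two of them real. They form a connected set, and each is positive on a single arc of $\RP^1$. We represent each stone by a path of real quartics that starts and ends in this set and crosses the discriminant transversally twice.
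\begin{itemize}
\item For $\ov$, the positive arc disappears and then reappears.
\item For $\kar$, a negative arc appears inside the positive one and then disappears.
\item For $>$, a negative arc appears inside the positive one, and then one of the two positive arcs disappears. For $<$, we reverse this path.
\end{itemize}
Join these paths into a loop $f_x$, $x\in\RP^1$, with the given necklace diagram. Between two consecutive stones $\ov$, the set $\{f\ge0\}\subset\RP^1\times\RP^1$ is a disc with one hole for each $\kar$. So its boundary has the required real scheme.

After a generic real analytic approximation, $f_x$ extends holomorphically to an annulus around $\RP^1$. Let $\mathcal Q$ be the space of complex quartics with $\Delta\ne0$, and let $\beta\in\pi_1(\mathcal Q)$ be the class of the upper boundary circle of the annulus. We shall modify the loop so that $\beta$ becomes trivial in the projectivization of $\mathcal Q$.

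It is classical (cf.\ \cite{BSD}) that the fibers of $(u,v):\mathcal Q\to\C^2\setminus\{\Delta=0\}$ are single orbits $SL(2,\C)/Q_8$. Here the quaternion group $Q_8$ acts on the four roots by double transpositions. The base is aspherical, with fundamental group the braid group $B_3$, so we have an exact sequence
\[
1\to Q_8\to\pi_1(\mathcal Q)\to B_3\to1 .
\]
The loop $\zeta$ of scalar multiples $e^{i\theta}f$ is central and maps to a generator of the kernel of $B_3\to PSL(2,\Z)$. As the monodromy is trivial, $\beta\in Q_8\,\zeta^{\Z}$.

In the middle of a stone $\ov$, the quartic is negative definite, with roots $y_1,y_2$ in the upper half-plane and their conjugates. There we may insert a loop of negative definite quartics that exchanges $y_1$ and $y_2$. This does not change the real scheme. The invariants of the inserted loop stay in the contractible set $\{\Delta<0\}\subset\R^2$, so its class lies in $Q_8$. It acts on the roots as $(y_1y_2)(\bar y_1\bar y_2)$, and hence has order 4.

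Let $\alpha,\alpha'$ be the classes obtained in this way from the two adjacent stones $\ov$, transported to a common base point. Between these stones one conjugate pair, say $y_1,\bar y_1$, becomes real and then non-real again. Along the two detours it makes two clockwise quarter-turns, so its members are exchanged. Thus $\alpha'$ acts as $(\bar y_1y_2)(y_1\bar y_2)$, differently from $\alpha$, and $Q_8=\langle\alpha\rangle\langle\alpha'\rangle$. Inserting suitable powers of the two loops, and approximating again, we achieve $\beta\in\zeta^{\Z}$.

Now the projective class $[f_x]$ extends smoothly over the rest of the upper hemisphere with $\Delta\ne0$. Extend it to the lower hemisphere by symmetry. The resulting map $\CP^1\to\CP^4$ meets the discriminant, a hypersurface of degree 6, in $12n$ positive points. So it has degree $2n$, and
\[
C=\{(x,y):f_x(y)=0\}
\]
is a smooth invariant surface of bidegree $(2n,4)$. It is a complex curve over the annulus and an unramified covering of the $x$-sphere elsewhere. Hence it is symplectic for $K\omega_x+\omega_y$, where $\omega_x,\omega_y$ are the standard area forms of the factors and $K$ is large. This proves (1).

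The double cover $X$ branched along $C$ fibers over the $x$-sphere, with torus fibers and $12n$ irreducible nodal fibers, all of them real. By \cite{Mo} it is $E(n)$. The conjugation lifts to an involution $c_X$ whose fixed point set is the double of $\{f\ge0\}$. The standard symplectic form on a branched cover is the pull-back of the form on the base plus a small exact form $d\eta$ that is positive on the kernel of the differential of the covering \cite{Au}. Replacing $\eta$ by $\frac12(\eta-c_X^*\eta)$ makes $c_X$ anti-symplectic.

Finally, $C$ is connected. Indeed, the two branch points of an arrow connect three sheets. A remaining one-sheeted component would be invariant, and would give a real root over the stones $\ov$. Siebert and Tian \cite{ST} proved that a connected symplectic surface of fiber degree at most 7 in a Hirzebruch surface is symplectically isotopic to a holomorphic curve, for some complex structure. Taking double covers along such a (non-equivariant) isotopy deforms our form to a K\"ahler one.
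\end{proof}

\section{Necklace calculus and applications}

We write $\sim$ between two sequences of weights if the corresponding products of matrices $M(w)$ agree in $PSL(2,\Z)$. Matrix multiplication gives
\[
(a,0,b)\sim(a+b),\qquad(a,1,b)\sim(a-1,b-1),\qquad(1,1,1)\sim\varnothing .
\]
Consider the blocks $P_a=To^a$ and $Q_{a,b}=To^aZTo^b$. Each contributes one run. When followed by a letter $T$, they have the weights
\[
P_a=(2,1-a),\qquad Q_{a,b}=(2,-a,0,2,1-b)\sim(2,2-a,1-b).
\]
Put $Q=Q_{2,2}$. The last formula gives
\begin{equation}\label{rules}
Q\sim(2,0,-1)\sim(1),\qquad Q_{a+2,1}P_b\sim(2,-a,0,2,1-b)=Q_{a,b}.
\end{equation}

\begin{theorem}\label{sharp}
For every $n\ge3$ there is a real elliptic surface $E(n)$ whose real part consists of $4n$ spheres and $n-1$ components of Euler characteristic zero. Thus the bound of Theorem~\ref{bound} is attained.
\end{theorem}

\begin{proof}
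Consider the cyclic word $Q_{4n-2,1}P_1^{2n-3}P_2Z$. By \eqref{rules}, the part before the last letter is equivalent to $(1)$. Appending $Z$ replaces the last weight $w$ by $(w-1,0)\sim(w,1,1)$. So the monodromy is trivial. The necklace diagram is
\[
\ov^{4n-2}<\ov\,(\kar\,\ov)^{n-2}\,\kar\,\ov^2< .
\]
It has $6n$ stones, of which $5n-1$ are $\ov$ and $n-1$ are pairwise separated $\kar$. By \cite{Sa} it defines a totally real fibration with a real section, which is maximal because it has only two arrows. Such fibrations are algebraic \cite{Sa,DS}. Let $J$ be an algebraic one. By the proof of Lemma~\ref{locus}, it suffices to find a real holomorphic torsor of $J$ with no real points over the interiors of the stones $\ov$.

We first construct a smooth torsor. Over a thin invariant disc $U$ containing a stone $\ov$, the largest root of the Weierstrass cubic defines a real section $\sigma$ of order two that avoids the nodes. Let $c$ be the real structure of $J$. For a real elliptic curve with two real components, the point given by the largest root is not of the form $\tau-c\tau$. So the composition of $c$ with the translation by $\sigma$ has no fixed point over the interior of the stone.

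Over $\partial U$, on the other hand, $\sigma=\tau-c\tau$ for a smooth section $\tau$. Indeed, this equation can be solved near the two real points of $\partial U$, where the fibers have connected real part. We extend $\tau$ arbitrarily over the upper half of $\partial U$, and the equation then defines it over the lower half. Translation by $\tau$ glues the twisted real structure over $U$ to the original one outside. We do this at every stone $\ov$.

Real holomorphic and smooth torsors are classified by the first equivariant cohomology of the sheaves $\mathcal J$ and $\mathcal J^\infty$ of holomorphic and smooth sections of $J$ avoiding the nodes; cf.\ \cite[Section~4]{DIK}. These sheaves are the quotients, by the same period sheaf $\Lambda$, of the sheaves of holomorphic and smooth sections of $L^{-1}$. The holomorphic sheaf has no equivariant cohomology in degree 2, and the smooth one has none in positive degrees. Hence
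\[
H^1_{\Z/2}(\mathcal J)\to H^2_{\Z/2}(\Lambda)=H^1_{\Z/2}(\mathcal J^\infty)
\]
is onto, and our smooth torsor is equivariantly diffeomorphic to a holomorphic one.
\end{proof}

\begin{theorem}\label{violate}
For every $n\ge3$ there is a totally real elliptic Lefschetz fibration $E(n)$ whose real part is the following surface $\Sigma_n$, where $r=\lfloor n/3\rfloor$:
\[
\Sigma_n=\begin{cases}
(8r-1)S^2\sqcup(3r-2)S_2\sqcup S_4,&n=3r,\\
(8r+4)S^2\sqcup3r\,S_2,&n=3r+1,\\
(8r+8)S^2\sqcup3r\,S_2\sqcup S_1,&n=3r+2.
\end{cases}
\]
Its real structure is anti-symplectic for a symplectic form deformation equivalent to a K\"ahler form. We have $\nu(\Sigma_n)=8n-4+\lfloor2(n-1)/3\rfloor$, so $\Sigma_n$ is not homeomorphic to the real part of any real elliptic surface $E(n)$.
\end{theorem}

\begin{proof}
Put $A=Q_{4,1}P_2$, $A'=Q_{8,1}P_1P_1P_2$ and $B=P_3P_2$. By \eqref{rules}, $A\sim A'\sim(1)$. Moreover,
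\begin{align*}
B\,(1,1)\,B&=(2,-2,2,-1,1,1,2,-2,2,-1)\\
&\sim(2,-2,2,-2,0,2,-2,2,-1)\\
&\sim(2,-2,2,0,-2,2,-1)\sim(2,-2,0,2,-1)=Q\sim(1).
\end{align*}
Define $A_1=A$ and $A_{r+1}=BAA_rB$. By induction, $A_r\sim(1)$. Therefore the cyclic words
\[
QQA_r,\qquad AAA_r,\qquad A'AA_r
\]
have trivial monodromy. Each of $QQ$, $A$, $A'$, $B$ has an even number of runs, and we give the first run the type $\ov$. In terms of stones,
\begin{gather*}
QQ=(\ov^2<\ov^2\,\kar^2>\kar^2),\qquad A=(\ov^4<\ov\,\kar^2),\\
A'=(\ov^8<\ov\,\kar\,\ov\,\kar^2),\qquad B=(\ov^3\,\kar^2).
\end{gather*}

The block $A_r$ consists of $r$ copies of $A$ and $2r-2$ copies of $B$. It has $18r-10$ stones, including $11r-6$ stones $\ov$ and $3r-2$ runs of type $\kar$, each of length 2. So the three diagrams have $6n$ stones, for $n=3r$, $3r+1$ and $3r+2$ respectively. Their numbers of stones $\ov$ are $11r-2$, $11r+4$ and $11r+9$, and their $\kar$-runs have as lengths the genera listed in the statement. Proposition~\ref{realize} gives the required fibrations.

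The values of $\nu$ are $26r-5$, $26r+4$ and $26r+12$. They exceed $8n-4$ by $2r-1$, $2r$ and $2r$. Since $s=n-1\ge2$, Theorem~\ref{bound} applies.
\end{proof}

Combining the same diagrams with Proposition~\ref{realize}(1) and Corollary~\ref{curves}, we obtain the following.

\begin{corollary}\label{quadric}
For every $n\ge3$ there is a smooth real pseudoholomorphic curve of bidegree $(2n,4)$ in $\CP^1\times\CP^1$ whose real scheme is not realized by any real algebraic curve of that bidegree. In bidegree $(6,4)$, such a scheme is $\langle7\sqcup1\langle2\rangle\sqcup1\langle4\rangle\rangle$. \qed
\end{corollary}

\begin{remark}
We do not obtain the full list of real parts of real elliptic surfaces $E(n)$, and we do not claim that $\lfloor2(n-1)/3\rfloor$ is the largest excess possible for Lefschetz fibrations.
\end{remark}

\end{document}
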